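\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\near}{\mathrm{near}}
\newcommand{\far}{\mathrm{far}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\lo}{\mathrm{lo}}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\begin{document}
\title[Global well-posedness and scattering below $L^2$]{Global well-posedness and scattering below $L^2$ for the cubic Schr\"odinger equation in the plane}
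\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing cubic Schr\"odinger equation on $\R^2$ is globally well-posed, and scatters, on a Banach space containing data of negative regularity and infinite mass. The data may be large and need have no symmetry. The result applies almost surely to a class of Wiener randomizations and localized Gaussian fields that are rougher than $L^2$ by a fixed power. The proof uses an almost conserved energy whose frequency cutoff is adapted to the solution. The main step shows that the large part of a solution visits only a one-dimensional set of frequencies, and so cannot absorb a tail that is spread over the plane.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Cauchy problem
\begin{equation}\label{ivp}
\left\{\begin{array}{l}
i\partial_tu+\Delta u=|u|^2u,\\
u(0,x)=f(x),\qquad x\in\R^2,\ t\in\R.
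\end{array}\right.
\end{equation}
Smooth solutions conserve the mass $\|u\|_2^2$ and the energy
$$E(u):=\frac12\|\nabla u\|_2^2+\frac14\|u\|_4^4.$$
The mass is also invariant under the scaling $u\mapsto N^{-1}u(N^{-2}t,N^{-1}x)$.

Colliander, Keel, Staffilani, Takaoka and Tao \cite{ckstt1} used the $I$-method to obtain global well-posedness in $H^s$, $s>2/3$, for the derivative Schr\"odinger equation with small mass. They announced the same range for the defocusing quintic equation on the line, and conjectured that the global theory for the derivative equation extends as far as the local one. Like \eqref{ivp}, these equations are $L^2$-critical, and both are now known to be globally well-posed in $L^2$ \cite{hgknv,dodson1}. For \eqref{ivp}, global results below the energy space began with Bourgain \cite{b98} and continued with the $I$-method \cite{ckstt2}. Scattering in $L^2$ was proved by Killip, Tao and Visan \cite{ktv} for radial data and by Dodson \cite{dodson2} for all data; Wang \cite{wang} has recently given another proof. In the Sobolev scale one can go no further. For $s<0$ there is norm inflation in $H^s$ \cite{cct}, and even blow-up of the $H^s$ norm in finite time \cite{wang}.

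The local theory, however, does not stop at $L^2$. It only requires that $e^{it\Delta}f\in L^4_{t,x}$, and random data of negative regularity often have this property. The question behind \cite{ckstt1} therefore returns: do these solutions exist globally when the data are large? The positive answers known to us for mass-critical equations come from invariant Gibbs measures, whose samples miss $L^2$ only logarithmically. See \cite{b96} for the torus, \cite{btt} for the quintic equation on the line, and \cite{deng} for \eqref{ivp} with radial data. For energy-critical equations one can do without an invariant measure, by estimating the energy of the nonlinear part $u-e^{it\Delta}f$; see \cite{bop,kmv,dlm,spitz,ssw}. In the mass-critical problem it is the mass of the nonlinear part that must be controlled, and its increment cannot be bounded by a Gronwall argument.

Our result is deterministic. For $0<\delta\le1$ and $\sigma>0$, let $Y=Y^{\delta,\sigma}$ be the Banach space with norm
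\begin{equation}\label{Y}
\begin{split}
\|f\|_Y:={}&\|f\|_{H^{-\sigma}}+\sup_N N^\delta\|e^{it\Delta}P_Nf\|_{L^4(\R\times\R^2)}\\
&+\sup_{N,q}N^{-\sigma}(N/\ell_q)^{(1+\delta)/2}\|\hat f\|_{L^2(q\cap\{N\le|\xi|\le2N\})}.
\end{split}
\end{equation}
Here $N\ge1$ is dyadic and $q$ runs over squares of side $\ell_q\in[N^{1-\delta},N]$. The first term lets the mass at frequency $N$ grow like a power of $N$. The second is the hypothesis of the local theory, with a little room. The third asks that, at coarse scales, this mass be spread over a set of frequencies of dimension greater than one. Note that $H^\delta\subset Y$.

\begin{theorem}\label{main}
For each $0<\delta\le1$ there is $\sigma>0$ with the following property. For every $f\in Y^{\delta,\sigma}$, the Duhamel form of \eqref{ivp} has a unique solution $u\in L^4(\R\times\R^2)$. One has $u-e^{it\Delta}f\in C(\R;L^2)$ and
\begin{equation}\label{massbound}
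\sup_{t\in\R}\|u(t)-e^{it\Delta}f\|_2\lesssim(1+\|f\|_Y)^2,
\end{equation}
and there are $f_\pm\in L^2$ such that
$$\lim_{t\to\pm\infty}\|u(t)-e^{it\Delta}(f+f_\pm)\|_2=0.$$
The solution is the limit in $L^4$ of the smooth solutions with data $P_{\le N}f$. The map $f\mapsto u$ is Lipschitz on bounded sets from $Y$ to $L^4(\R\times\R^2)\cap C_b(\R;H^{-\sigma})$.
\end{theorem}

\begin{corollary}\label{random}
There is $\alpha_0<1$ with the following property. Let $(g_n)_{n\in\Z^2}$ be independent random variables of mean zero, with moments of each order bounded uniformly in $n$. Let $f_n$ satisfy
$$\|\langle\xi-n\rangle^{10}\hat f_n\|_2\le C\langle n\rangle^{-\alpha}$$
for some $C$ and some $\alpha>\alpha_0$. Then, almost surely, the solution of \eqref{ivp} with data $f=\sum_ng_nf_n$ is global and scatters as in Theorem \ref{main}.
\end{corollary}

The corollary covers the usual unit-scale Wiener randomization of any function whose unit frequency pieces have norm $O(\langle n\rangle^{-\alpha})$. It also covers
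$$f(x)=\varphi(x)\sum_{n\in\Z^2}\frac{g_n}{\langle n\rangle^\alpha}e^{in\cdot x},$$
where $\varphi\ne0$ is Schwartz and the $g_n$ are standard Gaussians. This $f$ is almost surely not in $H^{\alpha-1}$, and for $\alpha=1$ it is a localized Gaussian free field. To our knowledge these are the first scattering results for a mass-critical equation with large random data of negative regularity that use neither symmetry nor an invariant measure.

Here is the idea of the proof. After rescaling, we split the solution into a large part $v$ of finite energy and a rough tail with very small $L^4$ norm. The tail has infinite mass. The danger is that $v$ moves through frequency space, absorbs the tail that travels with it, and uses the energy gained to reach still higher frequencies. A cutoff at a fixed frequency does not rule this out. We therefore tile frequency space by small squares of side $1/R$. The interaction Morawetz estimate shows that $v$ can carry appreciable mass into only about $R$ of them (Lemma \ref{count}). Those squares contain a negligible part of the tail, and we include that part in $v$ from the start. The rest of the tail never travels with an appreciable part of $v$, and the energy of $v$ is then almost conserved for all time.

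The splitting is in the spirit of \cite{b98,ckstt1}. The Morawetz identity we use is due to Planchon and Vega \cite{pv}; see also \cite{cgt}. Its use for bilinear estimates on nonlinear solutions goes back to these papers and to \cite{dodson2}, and versions uniform under translation appear in \cite{it,wang}. Lemma \ref{light} is a form of Dodson's long-time Strichartz estimate. The new ingredients are the counting lemma and the cutoff built from it.

The value of $\sigma$ that we obtain is small, and we have not tried to optimize it. In particular we do not reach the range $\alpha>3/4$ in which the free evolution in Corollary \ref{random} lies in $L^4$. We also do not know whether the third term in \eqref{Y} can be dropped.

\section{Notation}

Fix $\delta$. Implicit constants may depend on $\delta$, while exponents written $O(1)$ are absolute. We put $F(u):=|u|^2u$ and $\tau_af(x):=f(x+a)$. Spatial norms are written $\|\cdot\|_p$. Spacetime norms are written $\|\cdot\|_{L^p}$ or $\|\cdot\|_{L^p_tL^q_x}$, and are taken over the time interval under discussion. The Fourier transform is unitary, and Fourier support always refers to the spatial variables. The multiplier $P_{\le N}$ has a smooth radial symbol, equal to $1$ for $|\xi|\le N$ and to $0$ for $|\xi|\ge2N$. As usual $P_N:=P_{\le N}-P_{\le N/2}$ and $P_{>N}:=1-P_{\le N}$. Sums in $N,\lambda,\mu$ are dyadic.

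Squares $q$ have sides parallel to the axes, center $c_q$ and side $\ell_q$. We write $Cq$ for the concentric dilate and $\langle q\rangle:=1+|c_q|+\ell_q$. Fix $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$, and let $P_q$ have symbol $\prod_{j=1}^2\chi((\xi-c_q)_j/\ell_q)$. This symbol is $1$ on $q$ and vanishes off $2q$. The kernel of $P_q$ is $O(k_{\ell_q})$, where
$$k_\ell(a):=\ell^2\langle\ell a\rangle^{-10}.$$
We set
$$v_q^\near:=P_{10q}v,\qquad v_q^\far:=v-v_q^\near.$$

We use the spaces $U^p$ and $V^2$ adapted to $e^{it\Delta}$, as in \cite[Section 2]{hhk}. We need three facts about them. The first is the Strichartz estimate
\begin{equation}\label{strichartz}
\|g\|_{L^4}+\|g\|_{L^3_tL^6_x}+\|g\|_{L^\infty_tL^2_x}\lesssim\|g\|_{V^2}\lesssim\|g\|_{U^2}.
\end{equation}
The second is that, for smooth $g$ on an interval $J\ni t_0$,
\begin{equation}\label{dual}
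\|g\|_{V^2(J)}\lesssim\|g(t_0)\|_2+\sup_{\|\phi\|_{U^2}\le1}\Big|\int_J\!\int(i\partial_t+\Delta)g\cdot\bar\phi\,dx\,dt\Big|.
\end{equation}
For the third, let $\varrho\ge0$ and $\Omega\subset\R^2$. Suppose that $\iint\varrho|\phi|^2\le B\|\phi(0)\|_2^2$ for all free solutions $\phi$ with Fourier support in $\Omega$. Then every $g$ with Fourier support in $\Omega$ obeys
\begin{equation}\label{interp}
\iint\varrho|g|^2\lesssim B^{1/2}\|\varrho\|_{L^2}^{1/2}\|g\|_{V^2}^2.
\end{equation}
Indeed, $\varrho^{1/2}1_\Omega(D)$ maps $U^2$ and $U^4$ to $L^2$ with norms $a_2\lesssim B^{1/2}$ and $a_4\lesssim\|\varrho\|_{L^2}^{1/2}$. By \cite[Proposition 2.20]{hhk}, when $a_2\le a_4$ its norm on $V^2$ is $O(a_2(1+\log(a_4/a_2)))=O((a_2a_4)^{1/2})$. When $a_2>a_4$ one uses $V^2\subset U^4$.

\section{The a priori bound and the conservation laws}

If $f\in Y$ has compact Fourier support, then \eqref{ivp} has a global solution in $C(\R;H^\infty)$. Theorem \ref{main} is a consequence of the following estimate for these solutions.

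\begin{proposition}\label{global}
If $\sigma$ is small enough depending on $\delta$, then \eqref{massbound} holds for every $f\in Y$ with compact Fourier support.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{global}]
Dodson's theorem \cite{dodson2} provides a nondecreasing finite function $S$ such that the solution with data $g\in L^2$ is global and has $L^4$ norm at most $S(\|g\|_2)$.

We also use the following stability estimate. If $u,\tilde u$ are solutions on $I\ni t_0$ and $\|\tilde u\|_{L^4(I)}\le S_0$, then
\begin{equation}\label{stab}
\|u-\tilde u\|_{L^4(I)}\le C_{S_0}\|e^{i(t-t_0)\Delta}(u-\tilde u)(t_0)\|_{L^4(I)},
\end{equation}
provided that the norm on the right is small depending on $S_0$, or that $\|u\|_{L^4(I)}\le S_0$ as well. One proves this by subdividing $I$ and using the $L^{4/3}\to L^4$ Strichartz estimate. The mass of the data plays no role.

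Let $f$ be as in the proposition. Then $\|e^{it\Delta}f\|_{L^4}\lesssim\|f\|_Y$, so we can cut $\R$ into a number of intervals, controlled by $\|f\|_Y$, on which this norm is as small as we please. On such an interval pick $t_0$, and let $\tilde u$ be the solution with $\tilde u(t_0)=u(t_0)-e^{it_0\Delta}f$. By \eqref{massbound} and Dodson's theorem, $\|\tilde u\|_{L^4}$ is controlled by $\|f\|_Y$. Hence \eqref{stab} applies, and summing gives
$$\|u\|_{L^4(\R\times\R^2)}\le C(\|f\|_Y).$$

For general $f\in Y$ the data $P_{\le N}f$ are bounded in $Y$, and their free evolutions converge in $L^4$. By \eqref{stab} the corresponding solutions converge in $L^4$ to a solution $u$. Since $F(u)\in L^{4/3}$, the integral $\int_0^te^{-it'\Delta}F(u)\,dt'$ is continuous in $L^2$ and converges as $t\to\pm\infty$. The bound \eqref{massbound} passes to the limit. Uniqueness and Lipschitz dependence follow from \eqref{stab} and the Strichartz estimates.
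\end{proof}

\begin{proof}[Proof of Corollary \ref{random}]
Take $\delta=1/8$, take $\sigma\le1/100$ as in Theorem \ref{main}, and put $\alpha_0:=1-\sigma$. We may assume $\alpha\le1$. It suffices to show that $\mathbb E\|f\|_Y<\infty$.

Let $f_{n,k}$ be the Fourier restriction of $f_n$ to $n+k+[-\frac12,\frac12)^2$, so that $\|f_{n,k}\|_2\lesssim\langle k\rangle^{-9}\langle n+k\rangle^{-\alpha}$. By the triangle inequality in $k$, we may assume that $\hat f_n$ is supported in $n+[-\frac12,\frac12)^2$. The $f_n$ are then orthogonal.

We have $\mathbb E\sup_n\langle n\rangle^{-c}|g_n|<\infty$ for every $c>0$. Since $\alpha>1-\sigma$, this controls the first and third terms of \eqref{Y}. For the second term we use the inequality of Frank, Lewin, Lieb and Seiringer \cite[Theorem 1]{flls}: for orthogonal $\phi_n\in L^2(\R^2)$,
$$\Big\|\sum_n|e^{it\Delta}\phi_n|^2\Big\|_{L^2}\lesssim\Big(\sum_n\|\phi_n\|_2^{8/3}\Big)^{3/4}.$$
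By independence it gives
$$\mathbb E\|e^{it\Delta}P_Nf\|_{L^4}^4\lesssim\Big\|\sum_n|e^{it\Delta}P_Nf_n|^2\Big\|_{L^2}^2\lesssim N^{3-4\alpha}.$$
As $\delta+\frac34-\alpha<0$, we can sum in $N$.
\end{proof}

We next record the consequence of the local conservation laws on which the argument rests. Given a unit vector $e$, write $x=se+x'e^\perp$, and define
$$m_v(t,s):=\int|v|^2\,dx',\qquad j_v(t,s):=\im\int\bar v\,\partial_sv\,dx'.$$

\begin{definition}
For functions $v,\phi$ on $[0,T]\times\R^2$ we set
$$X(v,\phi):=\sup_{e,\ b\in\R}\int_0^T\!\!\iiint\big|\partial_s\big(v(t,s,x')\overline{\phi(t,s-b,x'')}\big)\big|^2\,dx'dx''ds\,dt.$$
Given also a function $h$, we let $\Err(v,h;\phi)$ be the supremum over $e$ and $b$ of
$$\Big|\iint(\sgn*m_\phi)\,\bar v\,\partial_sh\Big|+\Big|\iint m_\phi\,\bar vh\Big|+\Big|\iint(\sgn*j_\phi)\,\bar vh\Big|.$$
The integrals are over $[0,T]\times\R^2$, and the three weights are evaluated at $(t,s-b)$.
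\end{definition}

The quantity $X^{1/2}$ is a translation invariant seminorm in each argument. Thus convolving either argument with a finite measure costs at most the total variation of that measure. We use this, and the same observation for other norms taken uniformly over translations, without comment.

\begin{lemma}[\cite{pv}]\label{morawetz}
Suppose that $v,\phi\in C^1([0,T];H^\infty)$ solve
$$(i\partial_t+\Delta)v=c_1F(v)+h_1,\qquad(i\partial_t+\Delta)\phi=c_2F(\phi)+h_2,$$
with $c_1,c_2\ge0$. Then
\begin{align*}
X(v,\phi)\lesssim{}&\sup_t\big(\|v\|_2\|\nabla v\|_2\|\phi\|_2^2+\|v\|_2^2\|\phi\|_2\|\nabla\phi\|_2\big)\\
&+\Err(v,h_1;\phi)+\Err(\phi,h_2;v).
\end{align*}
\end{lemma}

\begin{proof}
We include the computation in order to identify the error terms. With $d_v:=\int|\partial_sv|^2dx'$ we have
\begin{align*}
\partial_tm_v+2\partial_sj_v&=2\im\int\bar vh_1\,dx',\\
\partial_tj_v+\partial_s\Big(2d_v-\frac12\partial_s^2m_v+\frac{c_1}2\int|v|^4dx'\Big)&=\re\int(\bar h_1\partial_sv-\bar v\partial_sh_1)\,dx',
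\end{align*}
and likewise for $\phi$. Differentiate
$$\iint\sgn(s-s'-b)\big(j_v(s)m_\phi(s')-m_v(s)j_\phi(s')\big)\,ds\,ds'$$
in time. The quartic terms contribute a nonnegative amount. The linear terms contribute
$$4\int\Big(d_vm_\phi+m_vd_\phi+\frac12\partial_sm_v\,\partial_sm_\phi-2j_vj_\phi\Big)ds,$$
where the densities of $\phi$ are evaluated at $s-b$. Expanding the square in the definition of $X$ shows that this integrand is exactly its inner integral in $x',x''$. The terms containing $h_1$ are
$$\int(\sgn*m_\phi)\re(\bar h_1\partial_sv-\bar v\partial_sh_1)-2(\sgn*j_\phi)\im(\bar vh_1)\,dx.$$
Integrating by parts in the term with $\partial_sv$ puts them in the required form. The terms containing $h_2$ are symmetric. Now integrate in time.
\end{proof}

\begin{lemma}\label{bilinear}
Uniformly in $a\in\R^2$ and in $e$,
\begin{equation}\label{radon}
\Big\|\partial_s\int v\,\overline{\tau_a\phi}\,dx'\Big\|_{L^2_{t,s}}^2+\|v\,\overline{\tau_a\phi}\|_{L^2_t\dot H^{1/2}_x}^2\lesssim X(v,\phi).
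\end{equation}
If $|e\cdot(\xi-\xi')|\ge\ell$ for all $\xi,\xi'$ in the Fourier supports of $v,\phi$ respectively, then
\begin{equation}\label{cross}
\sup_b\iint m_v(t,s)m_\phi(t,s-b)\,ds\,dt\le\ell^{-2}X(v,\phi).
\end{equation}
\end{lemma}

\begin{proof}
For fixed $t$ and $s$, the function of $(x',x'')$ in the definition of $X$ is the kernel of an operator of rank at most two. Its trace norm is therefore at most $\sqrt2$ times its Hilbert--Schmidt norm. Composing with a translation and taking the trace gives the first bound in \eqref{radon}. The second follows by averaging in $e$ and using Plancherel's theorem in polar coordinates. Finally, \eqref{cross} is Plancherel's theorem in $s$.
\end{proof}

\section{The almost conserved energy}

We now begin the proof of Proposition \ref{global}. By time reversal we consider only $t\ge0$. Choose a dyadic $N$ with $N^\sigma\sim C(1+\|f\|_Y)$, where $C$ is large depending on $\delta$, and put
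$$A:=N^{2\sigma},\qquad\eps:=N^{-\delta/2}=A^{-\delta/(4\sigma)}.$$
We choose three constants $C_1,C_2,C_3$, in this order and depending at most on $\delta$, and take a dyadic $K\sim A^{C_1}$ and
$$R:=K^{C_2},\qquad r:=1/R.$$
We then take $\sigma\le\min(1/100,\delta/2)$ so small that $\eps\le R^{-C_3}$. Thus any bound $A^{O(1)}$ is beaten by a small power of $K$, any bound $K^{O(1)}$ by a small power of $R$, and any bound $R^{O(1)}$ by $\eps^{-1/3}$.

Replace $f$ by $N^{-1}f(x/N)$, and rescale $u$ accordingly. We must show that $\|u(t)-e^{it\Delta}f\|_2\lesssim A$. For $\lambda\ge1$ the rescaled data satisfy
\begin{equation}\label{data}
\|P_{\le1}f\|_{H^1}\le A/2,\qquad\|P_\lambda f\|_2\le A\lambda^\sigma,\qquad\|e^{it\Delta}P_\lambda f\|_{L^4}\le\eps\lambda^{-\delta}.
\end{equation}

A \emph{cell} is a square $Q$ of side $r$ with center in $r\Z^2$. Let $\psi_Q(\xi)=\psi((\xi-c_Q)/r)\ge0$ be a smooth partition of unity with $\psi_Q$ supported in $2Q$. Write
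$$\Pi_Q:=\psi_Q(D),\qquad M_Q(g):=\int\psi_Q|\hat g|^2\,d\xi,\qquad\cQ:=\{Q:|c_Q|\le2K\}.$$
Since $N^\delta\gg KR$, the third term of \eqref{Y} applies to the rescaled cells and gives
\begin{equation}\label{spread}
\|\hat f\|^2_{L^2(2Q\cap\{|\xi|\ge1\})}\le A^2KR^{-1-\delta}\qquad(|c_Q|\le3K).
\end{equation}

Let $\eta>0$ be a small absolute constant, to be fixed in Lemma \ref{light}, and put $\theta:=10^{-6}\eta^2$.

\begin{definition}
A set $\cH\subset\cQ$ is \emph{admissible} if $\#\cH\le R^{1+\delta/2}$ and $M_Q(f)<\theta$ for all $Q\in\cQ\setminus\cH$. We then let $T(\cH)\in(0,\infty]$ be the first time at which $M_Q(u(t))=\theta$ for some $Q\in\cQ\setminus\cH$.
\end{definition}

Admissible sets exist, since $\sum_{Q\in\cQ}M_Q(f)\lesssim A^2K$. Fix one, and let $\cH^*$ be the set of cells with center within $10^4r$ of a cell of $\cH$. Define the free wave
$$z:=e^{it\Delta}\Big(1-\sum_{Q\in\cH^*}\Pi_Q\Big)P_{>1}f.$$
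We decompose
$$u=v+w,\qquad w=z+y,$$
where, with $G:=F(v+w)-F(v)$ and $h:=P_{\le4K}G$,
\begin{equation}\label{system}
\begin{aligned}
(i\partial_t+\Delta)v&=F(v)+h,&\qquad v(0)&=f-z(0),\\
(i\partial_t+\Delta)y&=P_{>4K}G,&y(0)&=0.
\end{aligned}
\end{equation}
As $u$ and $z$ are given and smooth, the second line is a cubic equation for $y$ alone. By the subcritical $H^1$ theory it has a solution in $H^\infty$, which continues as long as $\|v\|_{H^1}$ stays bounded.

Our almost conserved quantity is $E(v)$. The cells of $\cH^*$ hardly affect its initial size, because \eqref{spread} gives
$$\Big\|\sum_{Q\in\cH^*}\Pi_QP_{>1}f\Big\|_{H^1}^2\lesssim K^2R^{1+\delta/2}A^2KR^{-1-\delta}\ll1.$$
Hence
\begin{equation}\label{initial}
\|v(0)\|_{H^1}\le A,\qquad E(v(0))\lesssim A^4.
\end{equation}
Also, $y$ has Fourier support in $|\xi|\ge4K$, so by \eqref{spread}
\begin{equation}\label{compare}
|M_Q(u)^{1/2}-M_Q(v)^{1/2}|\le M_Q(z)^{1/2}\le A^{-1}\qquad(Q\in\cQ).
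\end{equation}

Let $T\le T(\cH)$ be finite. We measure the remainder on $[0,T]$ by
$$\kappa:=\sup_a\|(\tau_av)w\|_{L^2}+\|w\|_{L^4}.$$
Until further notice we assume the bootstrap hypotheses
\begin{equation}\label{boot}
\|v\|_{L^\infty_tH^1_x}\le A^3,\quad X(v,v)\le A^{13},\quad X(v,\phi)\le A^{13}\lambda^{3/2},\quad\kappa\le A^{-1}.
\end{equation}
Here $\lambda\ge1$ is arbitrary, and $\phi$ is any free solution of mass one with Fourier support in $|\xi|\le\lambda$.

Write $\rho:=|v|^2$ and, for $\ell>0$,
$$n_\ell(t):=\|\rho(t)\|_{\dot H^{1/2}}^2+\int k_\ell(a)\|v\,\overline{\tau_av}(t)\|_{\dot H^{1/2}}^2\,da.$$
By \eqref{radon} and \eqref{boot},
\begin{equation}\label{budget}
\int_0^Tn_\ell\,dt\lesssim A^{13}\qquad\text{for all }\ell>0.
\end{equation}

\section{Local estimates}

We have no bound for $v$ in $L^4$ that is polynomial in $A$. This section gives such bounds locally in frequency, away from $\cH$, and uses them to control $\kappa$. We begin with waves that are separated in frequency. Put
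$$B_q:=A^5\ell_q^{-1/3}\langle q\rangle^{1/4}.$$

\begin{lemma}\label{transversal}
If $g$ has Fourier support in $2q$, then
$$\sup_a\|(\tau_av_q^\far)g\|_{L^2}\lesssim B_q\|g\|_{L^4}^{1/3}\|g\|_{V^2}^{2/3}.$$
\end{lemma}

\begin{proof}
Let $\ell=\ell_q$. The identity $1-\chi_1\chi_2=(1-\chi_1)+\chi_1(1-\chi_2)$ splits $\tau_av_q^\far$ into two pieces. Each piece $W$ is the convolution of $v$ with a measure of bounded variation. Its Fourier support is separated from $2q$ by at least $\ell$ in a coordinate direction $e$.

Put $\varrho_\mu:=|P_\mu(|W|^2)|$. By \eqref{radon}, $\|\varrho_\mu\|_{L^2}\lesssim A^{13/2}\mu^{-1/2}$. We also have the pointwise bound
$$\varrho_\mu(t,x)\lesssim\mu\int\mu\langle\mu b\rangle^{-10}m_W(t,s+b)\,db.$$
So by \eqref{cross} and \eqref{boot}, every free solution $\phi$ with Fourier support in $2q$ obeys
$$\iint\varrho_\mu|\phi|^2\lesssim\mu\ell^{-2}A^{13}\langle q\rangle^{3/2}\|\phi(0)\|_2^2.$$
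H\"older's inequality and \eqref{interp} now give
$$\iint\varrho_\mu|g|^2\lesssim\min\Big(A^{13/2}\mu^{-1/2}\|g\|_{L^4}^2,\ A^{39/4}\mu^{1/4}\ell^{-1}\langle q\rangle^{3/4}\|g\|_{V^2}^2\Big).$$
Since $\sum_\mu\min(a_1\mu^{-1/2},a_2\mu^{1/4})\lesssim a_1^{1/3}a_2^{2/3}$, the lemma follows.
\end{proof}

Call a square $q$ \emph{light} if $\|\hat v(t)\|_{L^2(100q)}\le\eta$ for all $t\in[0,T]$.

\begin{lemma}\label{light}
If $\eta$ is a sufficiently small absolute constant, then for every light square $q$,
$$\|v_q^\near\|_{L^4}+\|v_q^\near\|_{L^3_tL^6_x}\le A^{O(1)}(1+B_q^2)(1+\ell_q^{-1}).$$
\end{lemma}

\begin{proof}
Define
$$\nu_q(t):=(1+B_q^2)\big(\ell_q^{-1}n_{\ell_q}(t)+\|vw(t)\|_2^2+\|w(t)\|_4^4\big),$$
and call an interval $J$ \emph{$q$-short} if $\int_J\nu_q\le\eta^2$. Let $\Theta$ be the supremum of
$$\|v_q^\near\|_{L^4(J)}+\|v_q^\near\|_{L^3_tL^6_x(J)}$$
over all light $q$ and all $q$-short $J\subset[0,T]$. By \eqref{budget} and \eqref{boot}, $[0,T]$ is a union of $A^{O(1)}(1+B_q^2)(1+\ell_q^{-1})$ intervals that are $q$-short. It therefore suffices to show $\Theta\lesssim\eta$.

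We claim that if $q$ is light and $J$ is $q$-short, then
\begin{equation}\label{claim}
\|P_qv\|_{V^2(J)}\lesssim\eta+\eta\Theta+\Theta^3.
\end{equation}
Write $\ell=\ell_q$ and apply \eqref{dual}. The initial term is at most $\eta$. It remains to estimate $\int_J\int(\rho v+h)\bar\varphi$, where $\varphi$ has Fourier support in $2q$ and $\|\varphi\|_{V^2}\lesssim1$. By Lemma \ref{transversal},
$$\|v\varphi\|_{L^2(J)}\lesssim\Theta+B_q,$$
and the same holds for $P_{\le4K}\varphi$. As $|G|\lesssim|v|^2|w|+|w|^3$, the contribution of $h$ is
$$\lesssim\|vw\|_{L^2(J)}(\Theta+B_q)+\|w\|_{L^4(J)}^3\lesssim\eta\Theta+\eta.$$
The contribution of $(P_{>\ell/2}\rho)v$ satisfies the same bound, because $\|P_{>\ell/2}\rho\|_2^2\lesssim\ell^{-1}n_\ell$.

In the remaining term $(P_{\le\ell/2}\rho)v$, frequency support lets us replace the last factor by $V:=P_{4q}v$. Note that $\|V\|_{L^4(J)}\lesssim\Theta$ and
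$$|P_{\le\ell/2}\rho|\lesssim k_\ell*\big(|v_q^\near|^2+|v_q^\far|^2\big).$$
The near part contributes $O(\Theta^3)$. By Lemma \ref{transversal}, the far part contributes
$$\lesssim B_q\int k_\ell(a)\|(\tau_av_q^\far)\bar V\|_{L^2(J)}\,da.$$
The product here has Fourier support in $|\xi|\ge\ell$. It is a superposition of translates of the functions $v\,\overline{\tau_{a'}v}$, with weight $O(k_\ell(a+a'))$. Since $k_\ell*k_\ell\lesssim k_\ell$, the last display is
$$\lesssim B_q\Big(\ell^{-1}\int_Jn_\ell\Big)^{1/2}\le\eta.$$
This proves \eqref{claim}.

Now cover $20q$ by $O(1)$ squares $q'$ of side $\ell/2$ centered in $20q$. By a partition of unity, $v_q^\near$ is a sum of the $P_{q'}v$ convolved with kernels bounded in $L^1$. Each $q'$ is light, since $100q'\subset100q$. Moreover $\nu_{q'}\lesssim\nu_q$, so a $q$-short interval is a union of $O(1)$ intervals that are $q'$-short. From \eqref{claim} and \eqref{strichartz} we obtain
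$$\Theta\lesssim\eta+\eta\Theta+\Theta^3.$$
The same inequality holds if the intervals $J$ are restricted to $[0,T']$, for any $T'\le T$. The restricted supremum vanishes at $T'=0$. It is continuous in $T'$, because the operators $P_{10q}$ are uniformly bounded on $L^4$ and $L^6$. Hence $\Theta\lesssim\eta$ if $\eta$ is small.
\end{proof}

We apply this lemma in two regions.

\begin{lemma}\label{tworegions}
\begin{itemize}
\item[(i)] For $\lambda\ge K/2$ and any $g$,
\begin{align}
\|P_\lambda v\|_{L^4}&\le A^{O(1)}\lambda^{-1/4},\label{highv}\\
\sup_a\|(\tau_av)P_\lambda g\|_{L^2}&\le A^{O(1)}\lambda^{-1/12}\|P_\lambda g\|_{L^4}^{1/3}\|P_\lambda g\|_{V^2}^{2/3}.\label{highg}
\end{align}
\item[(ii)] If $Q\in\cQ$ has center within $100r$ of the Fourier support of $z$, then
$$\|v_{2Q}^\near\|_{L^4}+\|\Pi_Qv\|_{L^4}\le R^{O(1)}.$$
\end{itemize}
\end{lemma}

\begin{proof}
(i) Cover the annulus $\lambda/2\le|\xi|\le2\lambda$ by $O(1)$ squares $q$ of side $\lambda/400$ centered in it. Then $100q\subset\{|\xi|\ge\lambda/4\}$, so $\|\hat v\|_{L^2(100q)}\lesssim A^3/\lambda$ and $q$ is light. Also $B_q\lesssim A^5\lambda^{-1/12}$. By Lemma \ref{light} and interpolation,
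$$\|v_q^\near\|_{L^4}\le\|v_q^\near\|_{L^3_tL^6_x}^{3/4}\|v_q^\near\|_{L^\infty_tL^2_x}^{1/4}\le A^{O(1)}\lambda^{-1/4}.$$
This gives \eqref{highv}. For \eqref{highg}, decompose $P_\lambda g$ over the same squares, and use the last display for $v_q^\near$ and Lemma \ref{transversal} for $v_q^\far$.

(ii) Fewer than $10^5$ cells $Q'$ have $2Q'$ meeting $200Q$, and by the definition of $z$ none of them belongs to $\cH$. Each satisfies $M_{Q'}(v)\le2\theta$. For $Q'\in\cQ$ this follows from \eqref{compare} and $T\le T(\cH)$, and otherwise from the $H^1$ bound. Thus $2Q$ is light, and Lemma \ref{light} applies.
\end{proof}

\begin{lemma}\label{remainder}
We have $\kappa+\|y\|_{V^2}\le R^{O(1)}\eps^{1/3}$.
\end{lemma}

\begin{proof}
Write $z=\sum_{Q\in\cQ}\Pi_Qz+z^\hi$, so that $z^\hi$ has Fourier support in $|\xi|\ge K$. There are $R^{O(1)}$ terms. By \eqref{data}, $z$ and each of these terms has $L^4$ norm at most $R^{O(1)}\eps$. For $\Pi_Qz$ we use Lemma \ref{transversal} with $q=2Q$, together with Lemma \ref{tworegions}(ii). For $z^\hi$ we use \eqref{highg} and \eqref{data}; the sum $\sum_\lambda\lambda^{-1/12+2\sigma/3}$ converges. We obtain
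$$\sup_a\|(\tau_av)z\|_{L^2}+\|z\|_{L^4}\le R^{O(1)}\eps^{1/3}.$$

Next, summing \eqref{highg} and taking $C_1$ large, we have
$$\sup_a\|(\tau_av)g\|_{L^2}\le A^{-1}\|g\|_{V^2}$$
whenever $g$ has Fourier support in $|\xi|\ge K$. Taking $g=y$ gives
$$\kappa\lesssim R^{O(1)}\eps^{1/3}+\|y\|_{V^2}.$$
Taking $g=P_{>4K}\phi$, with $\phi$ the test function in \eqref{dual}, gives
$$\|y\|_{V^2}\lesssim A^{-1}\kappa+\kappa^3\lesssim A^{-1}\kappa.$$
As $A$ is large, the lemma follows.
\end{proof}

\section{Proof of Proposition \ref{global}}

The effect of the forcing $h$ on the conservation laws is controlled by the following lemma, whose proof occupies the last two sections.

\begin{lemma}\label{increment}
Under the hypotheses \eqref{boot},
\begin{equation}\label{inc1}
\int_0^T\Big(|\langle h,v\rangle|+|\langle h,\Delta v\rangle|+|\langle h,F(v)\rangle|+\sum_{Q\in\cQ}|\langle h,\Pi_Qv\rangle|\Big)dt\le R^{O(1)}\kappa.
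\end{equation}
Moreover, for $\phi$ and $\lambda$ as in \eqref{boot},
\begin{equation}\label{inc2}
\Err(v,h;v)+\lambda^{-3/2}\Err(v,h;\phi)\le R^{O(1)}\kappa.
\end{equation}
\end{lemma}

We first close the bootstrap. By Lemma \ref{remainder}, the right sides of \eqref{inc1} and \eqref{inc2} are at most $1$, and $\kappa\le(2A)^{-1}$. From \eqref{system},
$$\Big|\frac d{dt}\|v\|_2^2\Big|\le2|\langle h,v\rangle|,\qquad\Big|\frac d{dt}E(v)\Big|\le|\langle h,\Delta v\rangle|+|\langle h,F(v)\rangle|.$$
With \eqref{initial} this gives $\|v\|_2\lesssim A$ and $\|v\|_{H^1}\lesssim A^2$ on $[0,T]$. Lemma \ref{morawetz} then gives $X(v,v)\lesssim A^{12}$ and $X(v,\phi)\lesssim A^6\lambda^{3/2}$. So each bound in \eqref{boot} improves by a factor of two.

The hypotheses hold at $T=0$, and the quantities in them are continuous in $T$. Only the supremum over $\lambda$ and $\phi$ needs comment. On an interval $[T,T']$ one has
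$$X(v,\phi)\le C_v\min\big(\lambda^2|T'-T|,\lambda\big)\le C_v\lambda^{3/2}|T'-T|^{1/2},$$
by the definition and by Lemma \ref{morawetz} respectively, where $C_v$ depends on Sobolev norms of $v$ and $h$. Thus \eqref{boot} holds for every finite $T\le T(\cH)$. On this range we have
\begin{equation}\label{goal}
\|u(t)-e^{it\Delta}f\|_2=\|v(t)+y(t)-e^{it\Delta}v(0)\|_2\lesssim A.
\end{equation}

It remains to find an admissible $\cH$ with $T(\cH)=\infty$. This is the purpose of the next lemma. What matters is that $R$ appears to the first power, whereas there are more than $R^2$ cells in $\cQ$.

\begin{lemma}\label{count}
Let $T\le T(\cH)$ be finite. The set
$$\cH':=\Big\{Q\in\cQ:\max_{0\le t\le T}M_Q(u(t))\ge\theta/2\Big\}$$
has $O(A^{19}R)$ elements.
\end{lemma}

\begin{proof}
We estimate the length of the curve $t\mapsto(M_Q(v(t)))_{Q\in\cQ}$ in $\ell^2$. There is a fixed Schwartz function $\Psi_0$ such that, with $\Psi(a):=r^2\Psi_0(ra)$,
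$$M_Q(v)=\int\Psi(a)e^{-ic_Q\cdot a}\langle\tau_av,v\rangle\,da.$$
The linear flow preserves $\langle\tau_av,v\rangle$. By \eqref{inc1}, the forcing $h$ contributes $O(1)$ to the length. The nonlinearity contributes to $\frac d{dt}\langle\tau_av,v\rangle$ the amount
$$D(t,a):=-i\int(\tau_a\rho-\rho)(\tau_av)\bar v\,dx.$$
Since $\|\tau_a\rho-\rho\|_{\dot H^{-1/2}}\le|a|\,\|\rho\|_{\dot H^{1/2}}$, we have
$$|D(t,a)|\le|a|\,\|\rho\|_{\dot H^{1/2}}\|v\,\overline{\tau_av}\|_{\dot H^{1/2}}.$$
The centers $c_Q$ lie in $r\Z^2$. Periodizing in $a$, and applying Parseval's identity and then Cauchy--Schwarz, we get
$$\sum_Q\Big|\int\Psi(a)e^{-ic_Q\cdot a}D(t,a)\,da\Big|^2\lesssim\int|\Psi(a)||D(t,a)|^2\,da\lesssim R^2n_r(t)^2.$$
By \eqref{budget}, the curve has length $O(A^{13}R)$.

Cut $[0,T]$ into $O(A^{13}R)$ intervals on each of which the length is at most $\theta/8$. If $Q\in\cH'$, then by \eqref{compare} we have $M_Q(v)\ge\theta/4$ at some time. Hence $M_Q(v)\ge\theta/8$ at the left endpoint of one of the intervals. At each endpoint only $O(A^6)$ cells can do this, since $\sum_QM_Q(v)\le A^6$.
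\end{proof}

There are finitely many admissible sets. Choose $\cH$ with $T(\cH)$ maximal, and suppose that $T:=T(\cH)$ is finite. By Lemma \ref{count} we have $\#\cH'\le R^{1+\delta/2}$, so $\cH'$ is admissible. Every cell of $\cQ\setminus\cH'$ has $M_Q(u)<\theta/2$ on $[0,T]$, so $T(\cH')>T$. This contradicts maximality. Therefore \eqref{goal} holds for all $t\ge0$. Since $A\sim(1+\|f\|_Y)^2$ in terms of the original data, Proposition \ref{global} follows. \hfill$\square$

\section{Proof of Lemma \ref{increment}: preliminaries}

To estimate the forcing we must use its oscillation, and the weights in $\Err$ interfere with this. We therefore separate their low and high frequencies. For $\gamma=\gamma(t,s)$ write $\gamma=\gamma^\lo+\gamma^\hi$, where $\gamma^\lo:=\chi(D_s/r)\gamma$, and put
$$\|\gamma\|_\Gamma:=\|\gamma\|_{L^\infty}+\|\gamma^\hi\|_{L^6_tL^2_s}.$$
This norm is invariant under translation in $s$. If $\gamma$ depends only on $t$, then $\gamma^\hi=0$.

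\begin{lemma}\label{weights}
The functions $m_v$, $\sgn*m_v$ and $\sgn*j_v$ have $\Gamma$ norm at most $R^{O(1)}$. For $\phi$ as in \eqref{boot}, the corresponding functions have $\Gamma$ norm at most $R^{O(1)}\lambda^{3/2}$.
\end{lemma}

\begin{proof}
The $L^\infty$ bounds are immediate. Let $\mathcal Lg:=(\sgn*g)^\hi$, which has symbol $2(1-\chi(\zeta/r))/(i\zeta)$. Then
\begin{equation}\label{Lbounds}
\|\mathcal Lg\|_2\lesssim R^{1/2}\|g\|_1,\qquad\|\mathcal Lg\|_2\lesssim R^2\|\partial_sg\|_2,\qquad\|\mathcal L\partial_sg\|_2\lesssim\|g\|_2.
\end{equation}

By \eqref{radon}, $\|\partial_sm_v\|_{L^2}\le A^{O(1)}$. Lemma \ref{morawetz} gives $X(\phi,\phi)\lesssim\lambda$, and $\partial_s\phi$ is the convolution of $\phi$ with a kernel of $L^1$ norm $O(\lambda)$. Hence
$$\|\partial_sm_\phi\|_{L^2}\lesssim\lambda^{1/2},\qquad\|\partial_sj_\phi\|_{L^2}\lesssim\lambda^{3/2}.$$
For every weight except $\sgn*j_v$, these estimates and \eqref{Lbounds} bound $\gamma^\hi$ in both $L^2_tL^2_s$ and $L^\infty_tL^2_s$. This suffices.

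For the last weight, let $\mu\ge1$ and write $v=v_1+v_2$ with $v_1:=P_{\le\mu}v$. As above, $\|\partial_sj_{v_1}\|_{L^2}\le A^{O(1)}\mu$. Also
$$j_v-j_{v_1}=\im\int(\bar v_2\partial_sv-v_2\partial_s\bar v_1)\,dx'+\partial_s\im\int\bar v_1v_2\,dx'.$$
We have $\|v_2\|_2\lesssim A^3/\mu$ and $\|v_1\|_{L^\infty_sL^2_{x'}}\lesssim A^3$. So at each time the first integral is $O(A^6/\mu)$ in $L^1_s$, and the second is $O(A^6/\mu)$ in $L^2_s$. By \eqref{Lbounds},
$$\|\mathcal Lj_v(t)\|_2\le R^{O(1)}\big(\mu^{-1}+a_\mu(t)\big),\qquad\|a_\mu\|_{L^2_t}\le\mu.$$
Thus $\|\mathcal Lj_v(t)\|_2\le R^{O(1)}\mu^{-1}$ outside a set of times of measure $\mu^4$. We also have $\|\mathcal Lj_v(t)\|_2\le R^{O(1)}$ for all $t$. Summing $\mu^{-6}\mu^4$ over dyadic $\mu\ge1$ gives the $L^6_t$ bound.
\end{proof}

\begin{lemma}\label{norms}
Uniformly in $e$,
$$\|v\|_{L^8}+\|v\|_{L^{12}}+\|\rho\|_{L^3_tL^\infty_sL^2_{x'}}\le A^{O(1)}.$$
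\end{lemma}

\begin{proof}
Sobolev embedding and \eqref{budget} give $\|v\|_{L^4_tL^8_x}\le A^{O(1)}$. The $H^1$ bound controls $v$ in $L^\infty_tL^8_x$ and $L^\infty_tL^{16}_x$. The first two estimates follow by H\"older's inequality.

For the third, $\|\rho\|_1+\|\nabla\rho\|_{8/5}\lesssim A^6$, so Bernstein's inequality gives
$$\|P_\mu\rho\|_{L^\infty_tL^2_x}\lesssim A^6\min(\mu,\mu^{-3/4}).$$
Interpolating with $\|P_\mu\rho\|_{L^2}\lesssim A^{13/2}\mu^{-1/2}$, we find
$$\|P_\mu\rho\|_{L^3_tL^\infty_sL^2_{x'}}\lesssim\mu^{1/2}\|P_\mu\rho\|_{L^3_tL^2_x}\le A^{O(1)}\min(\mu^{1/2},\mu^{-1/12}).$$
Now sum in $\mu$.
\end{proof}

\section{Proof of Lemma \ref{increment}: the multilinear estimate}

Since $|G|\lesssim|v|^2|w|+|w|^3$ and $P_{\le4K}$ is bounded on every $L^p$, Lemma \ref{norms} gives
$$\iint|v|^3|h|\lesssim\|v\|_{L^8}^4\|vw\|_{L^2}+\|v\|_{L^{12}}^3\|w\|_{L^4}^3\le A^{O(1)}\kappa.$$
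This handles the term $\langle h,F(v)\rangle$. All the other terms follow from one estimate.

\begin{lemma}\label{quadrilinear}
For every direction $e$, every $a\in\R^2$ and every $\gamma(t,s)$,
$$\Big|\int_0^T\!\!\int\gamma\,G\,\overline{\tau_av}\,dx\,dt\Big|\le R^{O(1)}\kappa\|\gamma\|_\Gamma.$$
\end{lemma}

Indeed, $h$, $\nabla h$ and $\Delta h$ are convolutions of $G$ with kernels of $L^1$ norm $O(K^2)$, and $\Pi_Q$ has a kernel bounded in $L^1$. Taking for $\gamma$ a suitable unimodular function of time gives the rest of \eqref{inc1}. Taking the weights of Lemma \ref{weights} gives \eqref{inc2}.

\begin{proof}[Proof of Lemma \ref{quadrilinear}]
We have
$$G=2|v|^2w+v^2\bar w+O(|v||w|^2+|w|^3).$$
The last term contributes $O((\kappa^2+\kappa^3)\|\gamma\|_{L^\infty})$. For the two terms linear in $w$ we split $\gamma$. By H\"older's inequality and Lemma \ref{norms}, the contribution of $\gamma^\hi$ is
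$$\lesssim\|vw\|_{L^2}\|\gamma^\hi\|_{L^6_tL^2_s}\|\rho\|_{L^3_tL^\infty_sL^2_{x'}}\le A^{O(1)}\kappa\|\gamma\|_\Gamma.$$

The weight $\gamma^\lo$ is $O(\|\gamma\|_{L^\infty})$ and has Fourier support in $|\xi|\le r$. Decompose each of the three factors of $v$ as
$$v=\sum_{Q\in\cQ}\Pi_Qv+v^\hi.$$
This produces $R^{O(1)}$ terms. Each contains $w$ and three pieces $v_1,v_2,v_3$, which may be translated or conjugated. Every piece satisfies $\|v_iw\|_{L^2}\le R^{O(1)}\kappa$. It therefore suffices to find, in each nonzero term, two pieces whose product has $L^2$ norm at most $R^{O(1)}$. In what follows, Fourier supports are taken before conjugation.

{\bf Case 1. Two pieces have Fourier supports at distance at least $r$.}

For these two pieces, \eqref{radon} gives
$$\|v_i\bar v_j\|_{L^2}\le r^{-1/2}\|v_i\bar v_j\|_{L^2_t\dot H^{1/2}_x}\le R^{O(1)}.$$

{\bf Case 2. Case 1 fails, and one piece is $v^\hi$.}

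Then all three pieces have Fourier support in $|\xi|\ge K$. By \eqref{highv}, each has $L^4$ norm at most $R^{O(1)}$.

{\bf Case 3. Case 1 fails, and all three pieces come from cells.}

Then the three centers are within $4r$ of one another. Exactly two of the four factors are conjugated. So the integral vanishes unless $w$ has a frequency of the form $\xi_i-\xi_j+\xi_k+\zeta$, where $\xi_i,\xi_j,\xi_k$ are frequencies of the three pieces and $|\zeta|\le r$. Such a frequency lies within $20r$ of all three centers. It has size less than $4K$, so it belongs to the Fourier support of $z$. By Lemma \ref{tworegions}(ii), each piece has $L^4$ norm at most $R^{O(1)}$.
\end{proof}

This completes the proof of Lemma \ref{increment}, and with it the proof of Theorem \ref{main}.

\begin{remark}
The dimension enters decisively when Lemma \ref{count} is combined with \eqref{spread}. The solution reaches about $R$ cells, and each cell holds a fraction $O(R^{-1-\delta})$ of the nearby tail. On the line a bounded range of frequencies contains only about $R$ cells, so the same count excludes none of them. The argument therefore gives no analogue of Theorem \ref{main} for the quintic equation discussed in \cite{ckstt1}, and we leave that question open.
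\end{remark}

\end{document}
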